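\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ptl}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\KK}{\mathcal K}

\begin{document}

\title[Soliton Resolution for Einstein-Wave Maps]{On Soliton Resolution for Large Data of the 2+1 Dimensional Equivariant Einstein-Wave Map System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth equivariant solution of the fully coupled 2+1 Einstein-wave map system with deficit angle less than $2\pi$ resolves into finitely many static self-gravitating solitons and a radiation term. The convergence holds in the energy norm and through all times, both for global solutions and at a finite final time. The coupling constant and the equivariance degree are arbitrary, and the target is any surface of revolution which is a sphere or a complete plane of infinite area.
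\end{abstract}
\maketitle

\section{Background and Introduction}

Let $(M,g)$ be a rotationally symmetric $2+1$ dimensional spacetime, let $N$ be a surface with metric $du^2+f(u)^2d\theta^2$, and let $U=(u,k\theta)$ be an equivariant map from $M$ to $N$, where $k\ge1$ is an integer. We study the system
\begin{equation}\label{ewm}
\mathbf E_{\mu\nu}=\kappa\,\mathbf T_{\mu\nu},\qquad \square_gu=\frac{q(u)}{r^2},\qquad q:=k^2ff'.
\end{equation}
Here $\mathbf E$ is the Einstein tensor, $\mathbf T_{\mu\nu}=\langle\ptl_\mu U,\ptl_\nu U\rangle-\frac12g_{\mu\nu}\langle\ptl^\sigma U,\ptl_\sigma U\rangle$, $r$ is the area radius and $\kappa>0$. The function $f$ is smooth and odd, with $f'(0)=1$. We allow two kinds of target:
\begin{enumerate}
\item[(a)] $f>0$ on $(0,\infty)$ and $\int_0^\infty f=\infty$, as for $\mathbb H^2$;
\item[(b)] $f>0$ on $(0,L)$, $f$ is odd about $L$ and $f'(L)=-1$, as for $\mathbb S^2$.
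\end{enumerate}
The zeros of $f$ are called \emph{poles}. Put $G(u):=k\int_0^u|f|$. In case (b) let $A:=G(L)=k\operatorname{Area}(N)/2\pi$. In case (a) let $A:=\infty$, with the convention $0\cdot A=0$.

We use $r$ as a coordinate, as in \cite[Section 4]{AGS}, and write
\[
g=w^{-2}(-c^2dt^2+dr^2)+r^2d\theta^2 ,
\]
where $w,c>0$, and $w=1$, $u=0$ on the axis. Radial light rays satisfy $dr/dt=\pm c$. Define
\[
s:=\log r,\qquad P:=\frac{r\ptl_tu}{c},\qquad \Phi:=\ptl_su,\qquad F:=\frac{kf(u)}{w}.
\]
The $tt$, $tr$ and $rr$ components of Einstein's equations and the wave equation give
\begin{subequations}\label{sys}
\begin{gather}
\ptl_s\log w=-\frac\kappa2(P^2+\Phi^2+F^2),\qquad r\ptl_t\log w=-\kappa cP\Phi,\label{eqw}\\
\ptl_s\log c=-\kappa F^2,\label{eqc}\\
r\ptl_tP=\ptl_s(c\Phi)-\frac{c\,q(u)}{w^2},\qquad r\ptl_t\Phi=\ptl_s(cP)-cP.\label{equ}
\end{gather}
\end{subequations}

\begin{proposition}\label{ident}
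With $H:=\frac c2(P^2+\Phi^2-F^2)$, we have
\begin{align}
r\ptl_t(P\Phi)-\ptl_sH&=-cP^2,\label{id1}\\
r\ptl_t(Pq)-\ptl_s(c\Phi q)&=c\big(q'P^2-q'\Phi^2-w^{-2}q^2\big).\label{id2}
\end{align}
\end{proposition}
\begin{proof}
By \eqref{equ}, the left side of \eqref{id1} equals
\[
-cP^2+\tfrac12(P^2+\Phi^2+F^2)\,\ptl_sc-cF^2\,\ptl_s\log w .
\]
The last two terms cancel by \eqref{eqw} and \eqref{eqc}. For \eqref{id2}, multiply the first equation of \eqref{equ} by $q(u)$.
\end{proof}

The energy inside radius $r$, divided by $2\pi$, is
\[
E(t,r):=\int_{-\infty}^{\log r}\frac w2(P^2+\Phi^2+F^2)\,ds=\frac{1-w(t,r)}\kappa .
\]
A \emph{regular solution} is a smooth solution of the above form on $[0,T_+)\times\mathbb R^2$, $0<T_+\le\infty$, such that
\[
E_0:=E(0,\infty)<1/\kappa .
\]
This says that the deficit angle $2\pi\kappa E_0$ is less than $2\pi$, which is part of asymptotic flatness. No further decay is assumed. We normalize $t$ so that the light ray leaving the axis at time $0$ is $r=t$, that is, $c(t,t)=1$. By Lemma \ref{basic}, $t$ is then comparable to proper time on the axis.

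Building on Gudapati's thesis \cite{diss}, Andersson, Gudapati and Szeftel \cite[Theorem 1.8]{AGS} proved that smooth asymptotically flat data of finite energy have a smooth, geodesically complete development when $k=1$, the target is of type (a), and $uf'(u)+f(u)>0$ for $u>0$. The asymptotic behaviour was taken up by Dodson and Gudapati \cite{DG}, who obtained scattering for two partial linearizations of \eqref{ewm}, with $k=1$ and small energy. Gudapati \cite{Gud} later treated the full system, again for small energy. Here we remove the restriction on the energy. Scattering can then fail because of static solutions, which we now describe.

A \emph{chain} of length $J\ge0$, where $\kappa JA<1$, is a sequence of poles $\ell_0=0,\ell_1,\dots,\ell_J$ with $\ell_j-\ell_{j-1}=\sigma_jL$ and $\sigma_j=\pm1$. In case (a) only $J=0$ is possible. For $1\le j\le J$ put
\[
G_j(u):=(j-1)A+\sigma_j\big(G(u)-G(\ell_{j-1})\big),
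\]
and define the \emph{soliton} $Q_j$ by
\begin{equation}\label{sol}
rQ_j'=\frac{\sigma_jk|f(Q_j)|}{1-\kappa G_j(Q_j)},\qquad G_j(Q_j(1))=(j-\tfrac12)A .
\end{equation}
It runs monotonically from $\ell_{j-1}$ to $\ell_j$ and approaches both values like a power of $r$. The functions $u=Q_j$, $w=c=1-\kappa G_j(Q_j)$ solve \eqref{sys} for $r>0$. Their spatial geometry joins a cone of angle $2\pi(1-\kappa(j-1)A)$ to one of angle $2\pi(1-\kappa jA)$. The shape of a soliton therefore depends on how many others it encloses. For static solutions of this self-dual type see Comtet and Gibbons \cite{CG}.

We measure convergence in the energy norm
\[
\|(v_0,v_1)\|^2:=\int_0^\infty\Big(v_1^2+(\ptl_rv_0)^2+\frac{v_0^2}{r^2}\Big)r\,dr .
\]
It is equivalent to the $\dot H^1\times L^2(\mathbb R^{2k+2})$ norm of $r^{-k}(v_0,v_1)$. For $k=1$ this is the topology of \cite{DG,Gud}, written in the coordinates $(t,r)$ instead of conformal ones. Put $\Lambda(t):=t$ if $T_+=\infty$, and $\Lambda(t):=T_+-t$ otherwise.

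\begin{theorem}[Soliton resolution]\label{main}
Let $\kappa>0$, $k\ge1$, and let the target be of type \textup{(a)} or \textup{(b)}. For every regular solution there are a chain of length $J\ge0$ with $JA\le E_0$, positive Lipschitz functions $\lambda_1,\dots,\lambda_J$, and a radiation term $\vec u_*$ such that, with $\lambda_{J+1}:=\Lambda$,
\[
\Big\|(u,\ptl_tu)(t)-\sum_{j=1}^J\Big(Q_j\Big(\frac{\cdot}{\lambda_j(t)}\Big)-\ell_{j-1},0\Big)-\vec u_*(t)\Big\|+\sum_{j=1}^J\frac{\lambda_j(t)}{\lambda_{j+1}(t)}\longrightarrow0
\]
as $t\to T_+$. The radiation term has the following form.
\begin{enumerate}
\item If $T_+=\infty$, then $\vec u_*=r^k(v,\ptl_tv)$, where $v$ is a radial finite energy solution of the free wave equation on $\mathbb R^{(2k+2)+1}$. Moreover $\ell_J=u(0,\infty)$.
\item If $T_+<\infty$, then $\vec u_*$ is independent of $t$ and has finite energy, and its first component vanishes at $r=0$.
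\end{enumerate}
In both cases there is $\delta_0>0$ such that
\begin{equation}\label{metric}
\sup_{r\le\delta_0\Lambda(t)}\Big|w(t,r)-1+\kappa\sum_{j=1}^J\big|G\big(Q_j(r/\lambda_j(t))\big)-G(\ell_{j-1})\big|\Big|\longrightarrow0 .
\end{equation}
\end{theorem}

In particular the number of solitons is less than $1/(\kappa A)$, whatever the data.

\begin{corollary}[Scattering]\label{scat}
A regular solution with $T_+=\infty$ scatters to a free wave in the energy norm in each of the following cases:
\begin{enumerate}
\item the target is of type \textup{(a)};
\item $E_0<A$, which is automatic if $\kappa A\ge1$;
\item $u(0,\infty)=0$ and $E_0<2A$, the inequality being automatic if $\kappa A\ge\frac12$.
\end{enumerate}
\end{corollary}

\begin{corollary}[No elastic collisions]\label{inel}
Suppose a regular solution on $(T_-,T_+)\ni0$ has no radiation in either time direction, in the sense that $JA=E_0$ at both ends. Then $J\le1$ and the solution is static.
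\end{corollary}

Theorem \ref{main} concerns smooth solutions, and it does not say which chains occur. If $T_+<\infty$, then $J=0$ means exactly that no energy concentrates at the axis. For $k=1$, regularity is deduced from non-concentration in \cite{AGS}. We do not use that result, and we do not prove its analogue for $k\ge2$.

The proof has the following plan. In Section 2 we separate the radiation from an interior region $r\ll\Lambda(t)$. In Section 3 we define a distance $d_K(t)$ from the innermost part of the solution to the $K$-soliton configurations, and prove two estimates. The first says that small average kinetic energy makes some $d_K$ small at some time. The second says that, while $d_K$ is small but dominates the exchange of energy with the exterior, $\lambda_K$ changes by a bounded factor and
\[
\int d_K\,dt\lesssim\lambda_K .
\]
In Section 4 these are combined to show that the solution cannot keep leaving the multi-solitons and returning to them.

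On Minkowski space, Struwe \cite{Str} showed that equivariant wave maps become singular only by bubbling. Resolution along a sequence of times is due to C\^ote \cite{Cote} and to Jia and Kenig \cite{JK}. For the round sphere, resolution through all times was proved by Duyckaerts, Kenig, Martel and Merle \cite{DKMM} when $k=1$, and by Jendrej and Lawrie \cite{JL} for all $k$. Theorem \ref{main} is the self-gravitating counterpart of these results.

We owe the architecture of the no-return argument to \cite{JL}. This includes the induction on the number of colliding solitons, the virial identity with a moving cutoff, and the use of virial-corrected momenta of attracting pairs to bound $\int d_K\,dt$. The joint use of two virial identities comes from \cite{JK}. The treatment of the self-similar region follows the method of \cite{CTZ,STZ,CKLS}; that method and the multiplier $r\ptl_r$ were applied to \eqref{ewm} in backward light cones in \cite{diss,AGS}.

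The main new ingredient is the proof of the second estimate, Proposition \ref{eject}. The metric depends nonlocally on the solution at the critical regularity, so we avoid linearizing around a multi-soliton. Instead we combine Bogomol'nyi's decomposition of the energy \cite{Bog} with an exact factorization \eqref{fact} of the coupled equations, and construct the multiplier from the solution itself. Gravity helps at one point. Outside the $j$th soliton the field decays like $r^{-k/(1-\kappa jA)}$, and $k/(1-\kappa jA)>1$ even for $k=1$.

\subsection*{Notation}
Constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend on $f,k,\kappa,E_0$, and on any parameter shown as a subscript. Unless otherwise stated, $L^p$ norms in space refer to the measure $ds$. A sequence that tends to its limit \emph{slowly} is one chosen by a diagonal argument.

\section{Energy and Radiation}

\subsection{Energy Estimates}
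From \eqref{eqw},
\begin{equation}\label{flux}
(c^{-1}\ptl_t\pm\ptl_r)E=\pm\frac w{2r}\big((P\pm\Phi)^2+F^2\big).
\end{equation}
Thus $E$ is nondecreasing in $r$ and along outgoing rays, and nonincreasing along ingoing rays. Let $w_0:=1-\kappa E_0>0$ and $c_0:=w_0^{-2}$.

\begin{lemma}\label{basic}
A regular solution has the following properties.
\begin{enumerate}
\item $E(t,\infty)=E_0$, $w_0\le w\le1$ and $c_0^{-1}\le c\le c_0$. Moreover
\begin{equation}\label{speed}
E(t',r)\le E(t,r+c_0|t-t'|).
\end{equation}
\item $|G(u(t,r))-G(u(t,r'))|\le|E(t,r)-E(t,r')|$. In particular $u$ is bounded.
\item If an $s$-interval of length at least $\log2$ carries a sufficiently small energy $\eps$, then there is a pole $\ell$ with $\sup|u-\ell|^2+\int|u-\ell|^2ds\lesssim\eps$ on it.
\item $u(t,\infty)$ is a pole independent of $t$, and $u(t,\cdot)$ and $E(t,\cdot)$ are continuous in $t$ for the uniform norm.
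\end{enumerate}
\end{lemma}
\begin{proof}
Start with any smooth choice of $t$. As $c$ is nonincreasing in $r$, it is bounded on compact time intervals. Following ingoing rays back to $t=0$ gives $E\le E_0$. Following outgoing rays back from large radii gives $E(t,\infty)\ge E_0$. Since $\kappa F^2\le-2\ptl_s\log w$, we have $c(t,r)/c(t,r')\le c_0$ for all $r,r'$. Taking the radius of the ray from $(0,0)$ as the new time gives $c(t,t)=1$ and the bounds on $c$. Now \eqref{speed} follows from $|\ptl_tE|\le c_0\ptl_rE$.

Part (2) follows from $|\ptl_sG(u)|=w|F\Phi|\le\ptl_sE$ and $|G(\pm\infty)|=\infty$. For (3), the Sobolev inequality gives $\sup f(u)^2\lesssim\eps$, and on the range of $u$ the function $|f|$ is comparable to the distance to the set of poles. Part (4) follows from (3), because by \eqref{speed} the energy near $r=\infty$ is small locally uniformly in $t$.
\end{proof}

For $0<x<E_0$ define the \emph{energy radius}
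\[
\rho_x(t):=\min\{r:E(t,r)=x\}.
\]
By \eqref{speed} it is $c_0$-Lipschitz. The scales in Theorem \ref{main} will be
\[
\lambda_j(t):=\rho_{(j-1/2)A}(t).
\]

\subsection{Virial Identities}
Let $R(t)>0$ be $c_0$-Lipschitz. Let $\chi_R$ be a fixed smooth function of $r/R$ which equals $1$ for $r\le R$ and $0$ for $r\ge2R$. Put
\[
\KK_R(t):=\int_{r\le2R}P^2ds,\qquad \mathcal S_R(t):=\int_{r\le R}c\,(q'\Phi^2+w^{-2}q^2)\,ds .
\]
Since $r|\ptl_t\chi_R|+|\ptl_s\chi_R|\lesssim1$, Proposition \ref{ident} gives, for almost every $t$,
\begin{align}
\frac d{dt}\int\chi_RP\Phi\,dr&=-\int_{r\le2R}cP^2ds+O\Big(\int_{R\le r\le2R}\big(P^2+|P\Phi|+|\Phi^2-F^2|\big)ds\Big),\label{V1}\\
\frac d{dt}\int\chi_RPq\,dr&=-\mathcal S_R+O\big(\KK_R+E(t,2R)-E(t,R)\big).\label{V2}
\end{align}
Both integrals on the left are $O(R\,\KK_R^{1/2})$.

\subsection{The Self-Similar Region}
Extend $c$ evenly in $r$. Let $\eta$ solve $\eta_t+c\eta_r=0$ with $\eta(0,r)=-r$, and put $\xi(t,r):=\eta(t,-r)$. Along a ray, \eqref{eqc} and \eqref{flux} give
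\[
\Big|\frac d{dt}\log|\eta_r|\Big|=|c_r|\lesssim\Big|\frac{dE}{dt}\Big|.
\]
A ray meets the axis at most once, so $\xi_t,\xi_r,\eta_t,-\eta_r\approx1$. Also $\xi=\eta$ on the axis and $\eta=0$ on $r=t$. In the coordinates $(\xi,\eta)$ we have $r_\xi=1/(2\xi_r)$, $r_\eta=1/(2\eta_r)$ and
\[
\ptl_\xi=r_\xi(c^{-1}\ptl_t+\ptl_r),\qquad\ptl_\eta=-r_\eta(c^{-1}\ptl_t-\ptl_r).
\]
Equations \eqref{eqc} and \eqref{equ} give
\begin{equation}\label{null}
\ptl_\xi\log|r_\eta|=-\frac{\kappa r_\xi F^2}r,\qquad 2ru_{\xi\eta}+r_\xi u_\eta+r_\eta u_\xi=\frac{2r_\xi r_\eta\,q(u)}{w^2r}.
\end{equation}
Set $\mathbf a:=(r^{1/2}u_\xi,r^{-1/2}f(u))$ and $\mathbf b:=(r^{1/2}u_\eta,r^{-1/2}f(u))$. By \eqref{flux} and \eqref{null},
\begin{equation}\label{ab}
E_\xi\approx|\mathbf a|^2,\qquad-E_\eta\approx|\mathbf b|^2,\qquad|\ptl_\eta\mathbf a|\lesssim\frac{|\mathbf b|}r,\qquad|\ptl_\xi\mathbf b|\lesssim\frac{|\mathbf a|}r .
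\end{equation}
We write $E[\xi,\eta]$ for $E$ in these coordinates. Define the monotone limits
\[
\xi_*:=\lim_{t\to T_+}\xi(t,0)\in(0,\infty],\qquad E_B(\eta):=\lim_{\xi\uparrow\xi_*}E[\xi,\eta],\qquad E_*:=\lim_{\eta\uparrow\xi_*}E_B(\eta).
\]
Fix $\delta_0\in(0,\frac12]$ so small that $\xi<\xi_*$ on $r\le\delta_0\Lambda(t)$.

\begin{lemma}\label{self}
For each $\delta\in(0,\delta_0]$, $E(t,\delta\Lambda(t))\to E_*$ as $t\to T_+$.
\end{lemma}
\begin{proof}
Let $(\xi_1,\eta_2)$ be the null coordinates of $(t,\delta\Lambda(t))$. Both tend to $\xi_*$. Fix $\eta_1\in[0,\xi_*)$, take $t$ so close to $T_+$ that $\eta_2>\eta_1$, and let $\xi_1<\xi_2<\xi_*$. On $[\xi_1,\xi_2]\times[\eta_1,\eta_2]$ we have
\[
r\gtrsim\delta\Lambda+(\xi-\xi_1)+(\eta_2-\eta),
\]
and one side of this rectangle has length $O(\Lambda)$. Hence $\iint r^{-2}d\xi\,d\eta\lesssim1/\delta$. By \eqref{ab}, the function $h(\eta):=E[\xi_2,\eta]-E[\xi_1,\eta]\approx\int_{\xi_1}^{\xi_2}|\mathbf a|^2d\xi$ satisfies
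\[
h'(\eta)\le C|\mathbf b(\xi_1,\eta)|^2\lesssim|\mathbf b(\xi_2,\eta)|^2+h(\eta)\int_{\xi_1}^{\xi_2}\frac{d\xi}{r^2}.
\]
Apply Gronwall's inequality and let $\xi_2\uparrow\xi_*$. This gives
\[
0\le E_B(\eta_2)-E[\xi_1,\eta_2]\lesssim_\delta\big(E_B(\eta_1)-E[\xi_1,\eta_1]\big)+\big(E_B(\eta_1)-E_*\big).
\]
Now let $t\to T_+$, and then $\eta_1\uparrow\xi_*$.
\end{proof}

\subsection{The Radiation Term}
We use Friedlander's radiation field in the following form \cite[Theorem 2.1]{DKM}. For $n\ge3$ and $\Psi\in L^2(\mathbb R)$ there is a radial finite energy free wave $v$ on $\mathbb R^{n+1}$ such that, as $t\to\infty$,
\begin{equation}\label{fried}
r^{\frac{n-1}2}(\ptl_tv,\ptl_rv,v/r)-(\Psi,-\Psi,0)(r-t)\to0\quad\text{in }L^2((0,\infty),dr).
\end{equation}

\begin{proposition}\label{rad}
There are a pole $\ell_*$ and a term $\vec u_*$ of the form stated in Theorem \ref{main} such that, as $t\to T_+$, $u(t,\delta_0\Lambda)\to\ell_*$ and
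\[
\|(u-\ell_*,\ptl_tu)-\vec u_*\|_{r\ge\delta_0\Lambda}+\|\vec u_*\|_{r\le\delta_0\Lambda}\to0 .
\]
If $T_+=\infty$, then $\ell_*=u(0,\infty)$.
\end{proposition}
\begin{proof}
\emph{The case $T_+=\infty$.} By Lemma \ref{self}, the energy in $\{r\ge\delta_0t,\ |\eta|\ge M\}$ tends to
\[
E_0-E_B(-M)+E_B(M)-E_* .
\]
This is small for large $M$, since $E_B(-M)\ge E(0,M)$.

In the strip $|\eta|\le M$ we have $r\approx\xi$ for large $\xi$. As $\int|\mathbf a|^2d\xi\lesssim1$, \eqref{ab} shows that $\mathbf b$ converges uniformly there as $\xi\to\infty$. It follows that
\[
|\mathbf a(\xi,\eta)|\le|\mathbf a(\xi,0)|+C_M/\xi ,
\]
and the right side is square integrable near $\xi=\infty$. So the integral of $|\mathbf a|^2dr$ over the strip at time $t$ tends to zero, and by \eqref{null} $r_\eta$ converges uniformly in the strip. At fixed $t$ we have $t-r=\int_0^\eta2|r_\eta|\,d\eta'$. Thus the map $\eta\mapsto t-r$ converges locally uniformly to a bi-Lipschitz bijection of $\mathbb R$. Therefore
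\[
r^{-1/2}(P-\Phi)=r^{1/2}u_\eta/|r_\eta|
\]
converges locally uniformly as a function of $r-t$. Call its limit $2\Psi$. By Fatou's lemma $\Psi\in L^2(\mathbb R)$.

Letting $M\to\infty$, we obtain
\[
r^{-1/2}(P,\Phi,F)-(\Psi,-\Psi,0)(r-t)\to0\quad\text{in }L^2((\delta_0t,\infty),dr).
\]
In particular $\|F\|_{L^2}\to0$ on $r\ge\delta_0t$. On this region $c\to1$ uniformly by \eqref{eqc}, and $f(u)\to0$ uniformly since $\|\Phi\|_{L^2}\lesssim1$. Hence $u-u(0,\infty)\to0$ in $L^2\cap L^\infty$ there. The claim follows from \eqref{fried} with $n=2k+2$.

\emph{The case $T_+<\infty$.} By \eqref{eqc} and \eqref{equ},
\[
|(\ptl_t\mp c\ptl_r)(P\pm\Phi)|\lesssim(1+|P|+|\Phi|)/r .
\]
Gronwall's inequality in small truncated backward cones shows that $P$ and $\Phi$ are bounded near each point $(T_+,r)$ with $r>0$. By \eqref{sys} and $c(t,t)=1$, the functions $u,w,c$ are Lipschitz there. The rays therefore extend to $t=T_+$, and $P\pm\Phi$ are Lipschitz along the corresponding rays. So $u,w,c,P,\Phi$ extend continuously to $\{t=T_+,\ r>0\}$. The energy near $r=\infty$ is uniformly small by \eqref{speed}. Hence $(u,\ptl_tu)$ converges in the energy norm on $r\ge r_0$, for each $r_0>0$.

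The ingoing ray through $(T_+,r)$ has $\xi=\xi_*+O(r)$. Following it back to a fixed $\eta<\xi_*$ gives $E(T_+,0+)\le E_B(\eta)$, so $E(T_+,0+)\le E_*$. By Lemma \ref{self}, the energy in $\delta_0\Lambda\le r\le r_0$ is thus arbitrarily small if $r_0$ is small and $t$ is then close to $T_+$. By Lemma \ref{basic}(3), $\ell_*:=u(T_+,0+)$ exists and is a pole, and the claim holds with $\vec u_*:=(u-\ell_*,\ptl_tu)(T_+)$.
\end{proof}

\section{Estimates Near Multi-Solitons}

\subsection{A Distance Function}
\begin{definition}
Let $K\ge1$ and $KA\le E_0$. A \emph{marking} at time $t$ consists of a chain of length $K$ and radii $0=r_0<r_1<\dots<r_K$. Its \emph{size} $D\ge0$ is given by
\[
D^2:=\sum_{j=1}^K|u(t,r_j)-\ell_j|^2+|E(t,r_K)-KA| .
\]
Let $d_K(t)$ be the infimum of the sizes of all markings, let $d_0:=0$, and let
\[
\Delta_K(t):=\inf_{r>0}\big(|E(t,r)-KA|+|E(t,2r)-KA|\big).
\]
\end{definition}
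By Lemma \ref{basic}, $d_K$ is bounded and continuous. Smallness of $\Delta_K$ means that an almost empty annulus separates the innermost energy $KA$ from the rest.

For $\sigma=\pm1$ we have the Bogomol'nyi identity
\[
\ptl_sE=\sigma\,\ptl_sG(u)+\frac w2\big(P^2+(\Phi-\sigma|F|)^2\big).
\]
Given a marking, integrate this over $[r_{j-1},r_j]$ with $\sigma=\sigma_j$ and sum over $j$. Since $|G(u)-G(\ell_j)|\lesssim|u-\ell_j|^2$, we obtain
\begin{equation}\label{bog}
\sum_{j=1}^K\int_{r_{j-1}\le r\le r_j}\big(P^2+(\Phi-\sigma_j|F|)^2\big)ds\lesssim D^2 ,
\end{equation}
and then
\begin{equation}\label{EG}
E=G_j(u)+O(D^2)\quad\text{on }[r_{j-1},r_j].
\end{equation}
In particular $d_{K-1}\lesssim d_K$.

\begin{lemma}\label{var}
Suppose that at times $t_n$ there are markings with a common chain and with sizes tending to zero. Then $r_{j-1}/\lambda_j\to0$ and $r_j/\lambda_j\to\infty$ for $1\le j\le K$. As functions of $r/\lambda_j(t_n)$, the fields at time $t_n$ satisfy
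\[
(u,E)\to(Q_j,G_j(Q_j))\ \text{locally uniformly},\qquad(P,\Phi)\to(0,\ptl_sQ_j)\ \text{in }L^2_{\rm loc}.
\]
\end{lemma}
\begin{proof}
By \eqref{EG}, $r_{j-1}<\lambda_j<r_j$ and $u(t_n,\lambda_j)\to Q_j(1)$. By \eqref{bog}, \eqref{EG} and $w=1-\kappa E$, on $(r_{j-1},r_j)$ we have
\[
\ptl_su=\frac{\sigma_jk|f(u)|}{\max(1-\kappa G_j(u),w_0/2)}+o_{L^2}(1).
\]
The first term on the right is a Lipschitz function of $u$, and $Q_j$ solves the same equation without error. Gronwall's inequality gives $u(t_n,\lambda_jr)-Q_j(r)\to0$ uniformly on the part of any compact subset of $(0,\infty)$ lying in $[r_{j-1}/\lambda_j,r_j/\lambda_j]$. As $Q_j$ never equals a pole, the endpoints tend to $0$ and $\infty$. The remaining assertions follow from \eqref{bog} and \eqref{EG}.
\end{proof}

The numbers $Q_j(1)$ determine the chain, and $u(t,\lambda_j(t))$ is continuous in $t$. Hence, on a time interval where $d_K$ is sufficiently small, all markings of small size have one and the same chain.

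\subsection{A Compactness Lemma}
\begin{lemma}\label{comp}
Let $I_n$ be compact time intervals, let $R_n:I_n\to(0,\infty)$ be $c_0$-Lipschitz, and let $0<\omega_n\to0$. Suppose that
\[
\sup_{I_n}\big(E(t,2R_n)-E(t,R_n)\big)\to0,\qquad\omega_n\sup_{I_n}R_n\le|I_n|,\qquad\frac1{|I_n|}\int_{I_n}\KK_{R_n}dt=o(\omega_n^2).
\]
Then, along a subsequence, there are $t_n\in I_n$ and an integer $K\ge0$ such that $E(t_n,R_n(t_n))\to KA$ and $d_K(t_n)\to0$.
\end{lemma}
\begin{proof}
\emph{Step 1: choice of times.} Pick one time in the first third of $I_n$ and one in the last third at which $\KK_{R_n}=o(\omega_n^2)$. By \eqref{V2}, the average of $\mathcal S_{R_n}$ between them tends to zero. By the weak type maximal inequality, the uncentered maximal function of $\KK_{R_n}\mathbf 1_{I_n}$ is $o(\omega_n^2)$ outside a set of measure $o(|I_n|)$. As $\mathcal S_{R_n}$ is bounded, there are $t_n\in I_n$ with
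\begin{equation}\label{good}
\mathcal S_{R_n}(t_n)\le o(1),\qquad\sup_{t_n\in W\subset I_n}\frac1{|W|}\int_W\KK_{R_n}dt=o(\omega_n^2),
\end{equation}
where $W$ ranges over intervals. In particular $\KK_{R_n}(t_n)\to0$.

\emph{Step 2: the limit at any scale is static.} Let $0<\mu_n\le R_n(t_n)$. Choose an interval $W_n\subset I_n$ of length $\omega_n\mu_n$ containing $t_n$. The system \eqref{sys} is invariant under scaling and under changes of the time coordinate. So we may rescale to $\mu_n=1$ and arrange $c(t,1)=1$, after which $|W_n|\approx\omega_n$.

Along a subsequence, $\log(2R_n(t_n))\to s_*\in[\log2,\infty]$, and we work on compact subsets of $\{s<s_*\}$. By the theorems of Arzel\`a--Ascoli and Helly, we may assume that $u(t_n)\to\bar u$ locally uniformly and $w(t_n)\to\bar w$ pointwise. Put
\[
\bar\Phi=\ptl_s\bar u,\qquad\bar F=kf(\bar u)/\bar w,\qquad\bar c=\exp\Big(-\kappa\int_0^s\bar F^2\Big).
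\]
Now take any $t_n'\in W_n$. The energy bound and $|W_n|\to0$ give $u(t_n')\to\bar u$ locally uniformly and $\Phi(t_n')\rightharpoonup\bar\Phi$. By \eqref{speed}, $w(t_n')\to\bar w$ at the continuity points of $\bar w$. Therefore $c(t_n')\to\bar c$ locally uniformly.

By \eqref{good}, there is an interval $W_n'\subset W_n$ of length at least $|W_n|/3$ at whose endpoints $\KK_{R_n}=o(\omega_n^2)$. Let $\zeta\in C_c^\infty(-\infty,s_*)$. Multiply the first equation of \eqref{equ} by $\zeta$, and also by $\zeta u$, integrate in $s$, and average over $W_n'$. All terms containing $P$ tend to zero. The first multiplier gives
\[
\ptl_s(\bar c\bar\Phi)=\bar c\,q(\bar u)/\bar w^2 .
\]
The second then gives
\[
\frac1{|W_n'|}\int_{W_n'}\!\int\zeta c\Phi^2\,ds\,dt\to-\int\bar c\,\bar u\big(\bar\Phi\,\ptl_s\zeta+\zeta q(\bar u)/\bar w^2\big)ds=\int\zeta\bar c\bar\Phi^2ds .
\]
Together with the weak convergence, this yields times $t_n'\in W_n'$ at which $(P,\Phi)\to(0,\bar\Phi)$ in $L^2_{\rm loc}$. Passing to the limit in the first equation of \eqref{eqw} at these times, we see that $\bar w$ is continuous and
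\[
\ptl_s\log\bar w=-\tfrac\kappa2(\bar\Phi^2+\bar F^2).
\]
The same equation at time $t_n$ now shows that $\int(P^2+\Phi^2)ds\to\int\bar\Phi^2ds$ over compact intervals. Thus $\Phi(t_n)\to\bar\Phi$ strongly in $L^2_{\rm loc}$.

The limit is a time independent solution of \eqref{sys}, and it is smooth by these equations. By \eqref{id1}, $\bar c(\bar\Phi^2-\bar F^2)$ is constant. It is integrable, so $\bar\Phi^2=\bar F^2$. If $\bar u$ equals a pole somewhere, then $\bar\Phi=0$ there, and $\bar u$ is constant by uniqueness for its differential equation. Otherwise $\bar\Phi$ never vanishes. In that case $s_*=\infty$, because the annulus $[R_n,2R_n]$ has vanishing energy, and $\bar u$ runs monotonically between two adjacent poles. Its energy is $\int|\ptl_sG(\bar u)|ds=A$, and \eqref{id2} gives
\begin{equation}\label{zero}
\int_{\mathbb R}\bar c\,\big(q'(\bar u)\bar\Phi^2+\bar w^{-2}q(\bar u)^2\big)ds=0 .
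\end{equation}
For a target of type (a) the second alternative cannot occur.

\emph{Step 3: there is no other energy.} Suppose we have found $K\ge0$ sequences of scales $\mu_n^1\ll\dots\ll\mu_n^K$ with nonconstant limits. Let $M_n\to\infty$ slowly. Then the annuli $[\mu_n^j/M_n,M_n\mu_n^j]$ are disjoint and lie in $r<R_n(t_n)$. Each carries energy $A+o(1)$, has boundary values of $u$ converging to adjacent poles, and contributes $o(1)$ to $\mathcal S_{R_n}(t_n)$ by \eqref{zero}.

Let $B_n$ be the rest of $(0,R_n(t_n)]$. If $\sup_{B_n}|f(u)|\not\to0$, Step 2 provides a further scale along a subsequence. Since $KA\le E_0$, this process stops. We may therefore assume $\sup_{B_n}|f(u)|\to0$. Then $q'(u)\to k^2$ and $q(u)^2\approx F^2$ on $B_n$, so \eqref{good} shows that the energy of $B_n$ tends to zero. On each component of $B_n$ the function $u$ is close to a single pole, and these poles form a chain. The radii $r_j=M_n\mu_n^j$ give markings with sizes tending to zero.
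\end{proof}

\subsection{The Ejection Estimate}
\begin{proposition}\label{eject}
Let $K\ge1$ and $KA\le E_0$. There is $\bar\eps>0$ such that, if $0<d_K\le\bar\eps$ and $\Delta_K\le d_K^4$ on a compact interval $I$, then
\[
\max_I\lambda_K+\int_Id_K\,dt\lesssim\min_I\lambda_K .
\]
\end{proposition}
\begin{proof}
Write $d=d_K(t)$. We shall choose a small $\gamma$, then a large $M$, and then $\bar\eps$. Until Step 4, constants without subscripts are independent of these three parameters. The chain is constant on $I$.

\emph{Step 1: the necks.} Let $x$ be one of the levels $jA\pm\gamma$ $(1\le j<K)$ or $(K-\frac12)A$. Define $l_x(t)$ by
\begin{equation}\label{lx}
\int_{l_x}^{l_x+1}E(t,e^s)\,ds=x .
\end{equation}
The profiles $G_j(Q_j)$ are strictly increasing. So Lemma \ref{var} shows, for small $\bar\eps$, that $E(t,e^{l_x+1})-E(t,e^{l_x})\gtrsim_\gamma1$ at any solution of \eqref{lx}. Hence the solution is unique and smooth in $t$, and $e^{l_x}\approx\rho_x$.

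For $1\le j<K$ write $l_\pm=l_{jA\pm\gamma}$, and call the $s$-interval $\Omega_j:=[l_-,l_++1]$ the $j$th neck. For small $\bar\eps$ the following hold:
\begin{itemize}
\item $\Omega_j$ carries energy $O(\gamma)$, and $|u-\ell_j|\lesssim\sqrt\gamma$ on it;
\item $\sigma_j(\ell_j-u)\approx\sqrt\gamma$ on $[l_-,l_-+1]$, and $\sigma_{j+1}(u-\ell_j)\approx\sqrt\gamma$ on $[l_+,l_++1]$;
\item $l_+-l_->4M$, and $|u-\ell_j|\gtrsim_{\gamma,M}1$ on $\Omega_j\setminus[l_-+2M,l_+-2M]$.
\end{itemize}
Indeed, for $Q=Q_j$ or $Q_{j+1}$ we have $|G(Q)-G(\ell_j)|\approx|Q-\ell_j|^2$ and $|\ptl_sQ|\lesssim|Q-\ell_j|$. The three statements then follow from Lemma \ref{var} and Lemma \ref{basic}(3).

Let $\delta_j$ be the minimum of $|u-\ell_j|$ on $\Omega_j$, attained at $s_j$. By \eqref{EG}, a nearly optimal marking has $\log r_j\in\Omega_j$. So $\delta_j\le d$, and $l_-+2M\le s_j\le l_+-2M$. If $\sigma_{j+1}=\sigma_j$, then $u$ crosses $\ell_j$ and $\delta_j=0$. Let
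\[
\mathcal A:=\{1\le j<K:\sigma_{j+1}=-\sigma_j\}.
\]

Since $\Delta_K\le d^4$, Lemma \ref{basic}(3) gives a point $s_K$ and a pole $\ell$ with $|E-KA|+|u-\ell|^2\lesssim d^4$ at $s_K$. The energy between $e^{s_K}$ and the last radius of a nearly optimal marking is $O(d^2)$, so $\ell=\ell_K$ by Lemma \ref{basic}(2). The marking with radii $e^{s_j}$ therefore has size $O(d)$, and it shows that $d^2\le\sum_{j\in\mathcal A}\delta_j^2+O(d^4)$. Hence $\mathcal A$ is not empty; in particular the hypotheses cannot hold if $K=1$. With $s_0=-\infty$, we conclude from this and \eqref{bog} that
\begin{equation}\label{defect}
\max_{j\in\mathcal A}\delta_j\gtrsim d,\qquad\sum_{j=1}^K\int_{s_{j-1}}^{s_j}\big(P^2+(\Phi-\sigma_j|F|)^2\big)ds\lesssim d^2 .
\end{equation}
Differentiating \eqref{lx} and using $r|\ptl_tE|\lesssim|P\Phi|$, we also get
\begin{equation}\label{ldot}
|l_x'|\lesssim_\gamma d\,e^{-l_x}.
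\end{equation}
The points $s_j$ will be used only in estimates at a fixed time.

\emph{Step 2: the interaction across a neck.} Fix $j\in\mathcal A$. Put $y=\sigma_j(\ell_j-u)$ and $\varphi(y)=\pm kf(u)$, with the sign that makes $\varphi'(0)=k$. The function $\varphi$ is odd. In Steps 2 and 3 we let $P,\Phi,F$ denote $r\ptl_ty/c$, $\ptl_sy$ and $\varphi(y)/w$. This changes $P$ and $\Phi$ by a common sign and $F$ by a sign, and \eqref{sys} holds with $\varphi\varphi'$ in place of $q$. Define
\[
z:=\Phi+F,\qquad p:=\frac\kappa2(P^2+z^2),\qquad\nu:=\frac{\varphi'(y)}w-\kappa F^2 .
\]
From \eqref{eqw} and \eqref{eqc} we have $\ptl_s(cF)=c\varphi'\Phi/w+\kappa FH$, and also $H=cp/\kappa-czF$. These give the exact equations
\begin{equation}\label{fact}
\ptl_sF=\nu\Phi+pF,\qquad r\ptl_tP=(\ptl_s-\nu)(cz)-cpF .
\end{equation}
On $\Omega_j$ we have $\int p\,ds\lesssim\gamma$ and $\nu=k/(1-\kappa jA)+O(\gamma)$. So for small $\gamma$,
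\[
1<\nu_0\le\nu\lesssim1\quad\text{on }\Omega_j,
\]
with a fixed constant $\nu_0$.

By \eqref{defect}, $\Phi+|F|$ is $O(d)$ in $L^2(l_-,s_j)$, and $\Phi-|F|$ is $O(d)$ in $L^2(s_j,l_++1)$. We can remove the absolute values. The function $y$ is positive at both ends of $\Omega_j$. If it is negative somewhere, then $y(s_j)=0$, so each component of $\{y<0\}$ lies on one side of $s_j$. On such a component $\int w|F|\Phi\,ds=\int|\varphi(y)|\,\ptl_sy\,ds=0$, and hence $\int w(\Phi^2+F^2)ds=\int w(\Phi\pm|F|)^2ds$. Therefore
\begin{equation}\label{zsmall}
\|P\|_{L^2(-\infty,l_++1)}+\|z\|_{L^2(l_-,s_j)}+\|\Phi-F\|_{L^2(s_j,l_++1)}\lesssim d .
\end{equation}

The tails of the two adjacent solitons are represented by the positive functions
\begin{align*}
Y(t,s)&:=\int_{l_-}^{l_-+1}F(t,s')\exp\Big(-\int_{s'}^s\nu\Big)ds',\\
Z(t,s)&:=F(t,l_++1)\exp\Big(-\int_s^{l_++1}(\nu+p)\Big).
\end{align*}
Here the fields are regarded as functions of $(t,s)$. We have $\ptl_sY=-\nu Y$, and by \eqref{fact},
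\[
(\ptl_s+\nu)(F-Y)=\nu z+pF,\qquad(\ptl_s-\nu-p)(F-Z)=\nu(\Phi-F).
\]
The function $F-Y$ vanishes somewhere in $[l_-,l_-+1]$, because its product with $\exp\int_{l_-}^s\nu$ has mean zero there. The function $F-Z$ vanishes at $l_++1$. Integrating from these zeros, and using \eqref{zsmall} and Young's inequality, we find
\begin{equation}\label{tails}
\|F-Y\|_{L^2\cap L^\infty(l_-,s_j)}+\|F-Z\|_{L^2\cap L^\infty(s_j,l_++1)}\lesssim d .
\end{equation}
In particular $Y(s_j)+Z(s_j)\lesssim d$. Put $\iota_j:=Y(s_j)Z(s_j)$. Since $\ptl_s\log(YZ)=p$,
\begin{equation}\label{YZ}
YZ\approx\iota_j\lesssim d^2,\qquad Y\lesssim d,\qquad|F|Y\lesssim d^2\qquad\text{on }[s_j,l_++1].
\end{equation}
On $[l_+,l_++1]$ we have $Z\approx\sqrt\gamma$, and so $Y\lesssim_\gamma d^2$. On the other hand $Y(l_+)\gtrsim_\gamma e^{-C(l_+-l_-)}$. Thus there is a fixed $\alpha>0$ with
\begin{equation}\label{sep}
e^{l_-}\lesssim_\gamma d^\alpha e^{l_+}.
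\end{equation}

Suppose now that $j$ attains the maximum in \eqref{defect}. Then $F\gtrsim d$ on all of $\Omega_j$. By the $L^2$ bound in \eqref{tails}, there is a fixed $M_0$ such that $Y\gtrsim d$ somewhere in $[s_j-M_0,s_j]$ and $Z\gtrsim d$ somewhere in $[s_j,s_j+M_0]$. Here we take $M\ge M_0$. It follows that $Y(s_j),Z(s_j)\gtrsim d$. Hence at every time
\begin{equation}\label{iota}
\sum_{j\in\mathcal A}\iota_j\gtrsim d^2 .
\end{equation}

We also need the time derivative of $Y$. By \eqref{eqw} and $\varphi''(y)=O(|y|)$, on $\Omega_j$ we have
\[
r|\ptl_tF|\lesssim|P|+|P\Phi|,\qquad r|\ptl_t\nu|\lesssim|P|(|F|+|\Phi|).
\]
So $\int_{l_-}^{l_-+1}|\ptl_tF|ds+\int_{\Omega_j}|\ptl_t\nu|ds\lesssim d\,e^{-l_-}$. With \eqref{ldot} this gives, on $\Omega_j$,
\begin{equation}\label{Yt}
Y\lesssim\sqrt\gamma\,e^{-\nu_0(s-l_-)},\qquad r|\ptl_tY|\lesssim_\gamma d\,e^{-(\nu_0-1)(s-l_-)}.
\end{equation}

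\emph{Step 3: a monotone quantity.} Let $\chi=1$ for $s\le l_-+M$ and $\chi=0$ for $s\ge l_-+2M$. Let $\psi=1$ for $s\le l_+$ and $\psi=0$ for $s\ge l_++1$. Let both be affine in $s$ in between. Define
\[
V_j:=\int_0^\infty P\big(\chi\Phi-(\psi-\chi)Y\big)\,dr .
\]
By \eqref{fact}, $Yr\ptl_tP=\ptl_s(czY)-cpFY$. Together with \eqref{id1}, this gives
\begin{align*}
V_j'={}&-\int\chi cP^2ds-\int\chi_s\,(H+czY)\,ds+\int\psi_s\,czY\,ds+\int(\psi-\chi)\,cpFY\,ds\\
&+\int rP\big(\chi_t(\Phi+Y)-\psi_tY\big)ds-\int(\psi-\chi)P\,r\ptl_tY\,ds .
\end{align*}
We estimate the six terms in order.
\begin{enumerate}
\item The first term is nonpositive.
\item We have $H+czY=cp/\kappa+cz(Y-F)$ and $|\chi_s|\le1/M$, and $\chi_s$ is supported to the left of $s_j$. By \eqref{zsmall} and \eqref{tails}, the second term is $O(d^2/M)$.
\item On $[l_+,l_++1]$ we have $\psi_s=-1$, $z=2Z+O_{L^2}(d)$ and $Y\lesssim_\gamma d^2$. By \eqref{YZ}, the third term is at most $-C^{-1}\iota_j+O_\gamma(d^3)$.
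\item In $\Omega_j$, to the left of $s_j$ we have $|F|Y\lesssim\gamma$ and $\int p\lesssim d^2$. To the right we have $|F|Y\lesssim d^2$ and $\int p\lesssim\gamma$. So the fourth term is $O(\gamma d^2)$.
\item By \eqref{ldot}, $r|\chi_t|+r|\psi_t|\lesssim_{\gamma,M}d$. Since $\Phi+Y=z-(F-Y)$, the fifth term is $O_{\gamma,M}(d^3)$.
\item By \eqref{Yt}, the sixth term is $O_\gamma(e^{-(\nu_0-1)M}d^2)$.
\end{enumerate}
Let $V:=\sum_{j\in\mathcal A}V_j$. By \eqref{iota},
\[
V'\le\Big(-C^{-1}+C\gamma+\frac CM+C_\gamma e^{-(\nu_0-1)M}+C_{\gamma,M}\,\bar\eps\Big)d^2 .
\]
Choosing $\gamma$, $M$ and $\bar\eps$ in this order, we obtain $-V'\gtrsim d^2$.

\emph{Step 4: integration.} From now on $\gamma$ and $M$ are fixed. Put $\mu:=\exp l_{(K-1/2)A}\approx\lambda_K$. Then $|\mu'|\lesssim d$ by \eqref{ldot}. By \eqref{zsmall}, \eqref{Yt} and \eqref{sep},
\[
|V_j|\lesssim d\,e^{l_-}\lesssim d^{1+\alpha}\mu .
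\]
After decreasing $\bar\eps$, the function $X:=-V/\mu$ therefore satisfies
\[
|X|\lesssim d^{1+\alpha},\qquad X'\ge\frac{C^{-1}d^2-Cd^{2+\alpha}}\mu\gtrsim\frac{d^2}\mu .
\]
Consequently
\[
\int_I\frac d\mu\,dt\lesssim\int_I\frac{X'}d\,dt\lesssim\int_I|X|^{-\frac1{1+\alpha}}X'\,dt\lesssim1 .
\]
As $|(\log\mu)'|\lesssim d/\mu$, we get $\max_I\mu\lesssim\min_I\mu$, and then $\int_Id\,dt\lesssim\min_I\mu$.
\end{proof}

\section{Soliton Resolution for Large Data}

\subsection{A No-Return Theorem}
\begin{theorem}\label{noreturn}
Let $K\ge1$ and $KA\le E_0$. Let $I_n=[a_n,b_n]$ be time intervals such that
\[
\sup_{I_n}\Delta_K\to0,\qquad d_K(a_n)+d_K(b_n)\to0 .
\]
Then $\sup_{I_n}d_K\to0$.
\end{theorem}
\begin{proof}
We use induction on $K$, assuming nothing when $K=1$. We pass to subsequences freely.

\emph{Step 1: short intervals.} We first prove the conclusion when $|I_n|=o(\mu_n)$, where $\mu_n:=\lambda_K(a_n)$. Apply Lemma \ref{var} at the times $a_n$, and let $M_n\to\infty$ slowly. Then the radii $r^-=\mu_n/M_n$ and $r^+=M_n\mu_n$ satisfy $|I_n|=o(r^-)$, and at time $a_n$
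\[
(u,E)\to(\ell_{K-1},(K-1)A)\ \text{ on }[r^-/2,4r^-],\qquad(u,E)\to(\ell_K,KA)\ \text{ on }[r^+/2,4r^+].
\]
By \eqref{speed}, the limits of $E$ hold on $[r^\pm,2r^\pm]$ uniformly for $t\in I_n$. So do the limits of $u$, by Lemma \ref{basic}(3) and continuity in $t$.

If $K=1$, the radius $r^+$ gives the required markings. If $K\ge2$, then $\sup_{I_n}\Delta_{K-1}\to0$, and $d_{K-1}\lesssim d_K\to0$ at the endpoints. By induction, at all $t\in I_n$ there are markings of length $K-1$ whose sizes tend to zero uniformly. The energy between their last radius and $r^-$ is $o(1)$, so their chains end at $\ell_{K-1}$ by Lemma \ref{basic}(2). Appending $r^+$ and $\ell_K$ shows that $\sup_{I_n}d_K\to0$.

\emph{Step 2: the virial inequality.} Write $d=d_K$. Suppose that $\max_{I_n}d\ge\eps$ for a fixed $\eps\in(0,\bar\eps]$. Choose $\eps_n\to0$ larger than $d(a_n)$, $d(b_n)$ and $\sup_{I_n}\Delta_K^{1/4}$. After shrinking $I_n$ around a point where $d\ge\eps$, we have
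\[
d(a_n)=d(b_n)=\eps_n,\qquad\Delta_K\le\eps_n^4\le d^4\quad\text{on }I_n .
\]
For fixed $\vartheta\in(0,A/2)$, Lemma \ref{var} shows that $\rho_{KA-\vartheta}/\lambda_K$ is bounded at $a_n$ and $b_n$. So we can let $\vartheta_n\to0$ slowly, with $\vartheta_n\ge\eps_n$, in such a way that $R_n:=\rho_{KA-\vartheta_n}$ satisfies
\[
\eps_nR_n=o(\lambda_K)\quad\text{at }a_n\text{ and }b_n .
\]

At each $t\in I_n$ there is an $r$ such that $E(t,r)$ and $E(t,2r)$ are within $2\eps_n^4$ of $KA$. Then $R_n\le r$, and so $E(t,2R_n)\le KA+2\eps_n^4$. Thus the annulus $[R_n,2R_n]$ carries energy at most $2\vartheta_n$. Also, the part of $r\le2R_n$ beyond the last radius of a nearly optimal marking carries energy $O(d^2)$. So \eqref{bog} gives
\[
\int_{r\le2R_n}\big(P^2+(|\Phi|-|F|)^2\big)ds\lesssim d^2 .
\]
By the Cauchy--Schwarz inequality, the error term in \eqref{V1} is $O(\sqrt{\vartheta_n}\,d)$. The quantity differentiated there is $O(R_nd)$. Integrating over $I_n$, we obtain
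\begin{equation}\label{vir}
\int_{I_n}\KK_{R_n}dt\le o(1)\Big(\lambda_K(a_n)+\lambda_K(b_n)+\int_{I_n}d\,dt\Big).
\end{equation}

\emph{Step 3: an excursion with little kinetic energy.} Note that $|(\log\lambda_K)'|\le c_0/\lambda_K$. If $\int_{I_n}dt/\lambda_K\to0$, then $|I_n|=o(\lambda_K(a_n))$, which Step 1 excludes. So there is a fixed $\beta\in(0,1]$ such that each $I_n$ can be divided into consecutive closed intervals $W$, called cells, with
\[
\beta\le\int_W\frac{dt}{\lambda_K}\le2\beta .
\]
On a cell $W$ and its neighbours we have $\lambda_K\approx_\beta|W|$. Call $W$ \emph{active} if $\max_Wd\ge\eps$, and let $\Sigma_n>0$ be the total length of the active cells.

Proposition \ref{eject} applies to each maximal run of inactive cells. Each such run borders an active cell, and each active cell borders at most two runs. Since $d\lesssim1$, it follows that
\[
\lambda_K(a_n)+\lambda_K(b_n)+\int_{I_n}d\,dt\lesssim_\beta\Sigma_n .
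\]
By \eqref{vir}, $\int_{I_n}\KK_{R_n}dt=o(\Sigma_n)$. Hence there is an active cell $W_n$ such that the integral of $\KK_{R_n}$ over $W_n$ and its neighbours is $o(|W_n|)$. Choose $t_n\in W_n$ with $d(t_n)\ge\eps$, and now put $\mu_n:=\lambda_K(t_n)$. If $\tau_n\to0$ slowly, then
\begin{equation}\label{quiet}
\int_{I_n\cap\{|t-t_n|\le\tau_n\mu_n\}}\KK_{R_n}dt=o(\tau_n^5\mu_n).
\end{equation}

\emph{Step 4: the excursion is short.} By the pigeonhole principle there is $\hat R_n\in[2\mu_n,\mu_n/\tau_n]$ such that the energy in $[\hat R_n/2,4\hat R_n]$ at time $t_n$ tends to zero. Put $\tilde R_n:=\min(R_n,\hat R_n)$. On the time interval in \eqref{quiet}, the energy in $[\tilde R_n,2\tilde R_n]$ tends to zero uniformly, by \eqref{speed} and Step 2. On that interval we also have $\lambda_K\le\tilde R_n\le R_n$, so
\begin{equation}\label{level}
(K-\tfrac12)A\le E(t,\tilde R_n)\le KA .
\end{equation}

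If $t_n-\tau_n\mu_n<a_n$, let $a_n':=a_n$. Otherwise apply Lemma \ref{comp} on $[t_n-\tau_n\mu_n,t_n]$, with the radius $\tilde R_n$ and $\omega_n=\tau_n^2$. Its hypotheses hold by \eqref{quiet}, and by \eqref{level} the integer it produces is $K$. In either case we obtain $a_n'\in I_n\cap[t_n-\tau_n\mu_n,t_n]$ with $d(a_n')\to0$. In the same way we obtain $b_n'\in I_n\cap[t_n,t_n+\tau_n\mu_n]$ with $d(b_n')\to0$.

Now $b_n'-a_n'=o(\lambda_K(a_n'))$. Step 1 gives $d(t_n)\to0$, which contradicts $d(t_n)\ge\eps$.
\end{proof}

\subsection{Proof of the Main Results}
\begin{proof}[Proof of Theorem \ref{main}]
Take $T_n\uparrow T_+$ and $I_n=[T_n,T_n+\Lambda(T_n)/2]$. Let $R_n=\vartheta_n\Lambda(T_n)$, where $\vartheta_n\to0$ slowly. By Lemma \ref{self} and monotonicity in $r$, $E\to E_*$ uniformly on $I_n\times[R_n,2R_n]$. By \eqref{V1}, the average of $\KK_{R_n}$ over $I_n$ tends to zero. So Lemma \ref{comp} applies with $\omega_n\to0$ slowly. It gives an integer $J\ge0$ and times $t_n\uparrow T_+$ with
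\[
E_*=JA,\qquad d_J(t_n)\to0 .
\]
If $J\ge1$, Lemma \ref{self} shows that $\Delta_J(t)\to0$. Theorem \ref{noreturn} on the intervals $[t_n,t_{n+1}]$ then gives
\begin{equation}\label{dJ}
d_J(t)\to0\quad\text{as }t\to T_+ .
\end{equation}
This is trivial if $J=0$. In particular the chain is constant for $t$ near $T_+$.

Lemma \ref{var} now applies along every sequence of times tending to $T_+$. It gives $\lambda_j/\lambda_{j+1}\to0$ for $j<J$. It also gives $\lambda_J/\Lambda\to0$ when $J\ge1$, because $E(t,M\lambda_J)$ has a limit less than $JA$ for each fixed $M$, while $E(t,\delta_0\Lambda)\to JA$.

Let $M(t)\to\infty$ slowly. On the annulus $[\lambda_j/M,M\lambda_j]$ we have
\[
(u,\ptl_tu)-(Q_j(\cdot/\lambda_j),0)\to0
\]
in the energy norm. Together these annuli carry energy $JA+o(1)$. Their complement in $(0,\delta_0\Lambda]$ therefore carries energy $o(1)$. Number its components from $0$ to $J$. By Lemma \ref{basic}(3), $(u-\ell_j,\ptl_tu)\to0$ in the energy norm on the $j$th component, and $u(t,\delta_0\Lambda)\to\ell_J$. Hence $\ell_*=\ell_J$ in Proposition \ref{rad}.

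The sum $\sum_j(Q_j(\cdot/\lambda_j)-\ell_{j-1},0)$ has the same limits on the annuli and on these components, because the scales separate and the solitons have power tails. It also tends to $(\ell_J,0)$ in the energy norm on $r\ge\delta_0\Lambda$. Combining this with Proposition \ref{rad} proves the decomposition.

Finally, $E$ and the sum in \eqref{metric} are both nondecreasing in $r$. They agree up to $o(1)$ on the annuli, at $r=0$ and at $r=\delta_0\Lambda$, and they vary by $o(1)$ on each remaining component. Since $w=1-\kappa E$, this proves \eqref{metric}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{scat}]
We have $JA\le E_0<1/\kappa$, and a chain with $\ell_J=0$ has even length. So $J=0$ in each case.
\end{proof}

\begin{proof}[Proof of Corollary \ref{inel}]
If $J=0$, then $E_0=0$ and the solution is Minkowski space. Let $J\ge1$. With the normalization $c(t,|t|)=1$, Lemma \ref{basic} holds on $(T_-,T_+)$, and hence so do Section 3 and Theorem \ref{noreturn}. Since $E_0=JA$, we have $\Delta_J\equiv0$. By \eqref{dJ}, $d_J\to0$ at both ends, so Theorem \ref{noreturn} gives $d_J\equiv0$. Apply Lemma \ref{var} at a fixed time. If $J\ge2$, it gives $\lambda_1/\lambda_2=0$, which is impossible. So $J=1$, and the lemma gives $u=Q_1(r/\lambda_1)$ and $P\equiv0$.
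\end{proof}

\end{document}
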